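\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problems}[theorem]{Problems}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Soc}{Soc}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
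\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fd}{\mathfrak d}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\ssl}{\mathfrak{sl}}

\begin{document}

\title[Block's classification in higher rank]{Block's classification in
higher rank: simple $\gl_n$-modules and difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Block's description of the simple $\ssl_2$-modules to a class of
algebras containing the central quotients of $U(\gl_n)$ and of all finite
$W$-algebras of type $A$. Every simple module is the socle of exactly one
standard module, built from a simple Gelfand-Tsetlin module and an
irreducible system of rational difference equations. We compute its
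annihilator and its Gelfand-Kirillov dimension from these data. The module
is holonomic exactly when the system has finite rank, and every irreducible
system of finite rank occurs. Thus Block's bijection extends to all simple
holonomic modules. Systems of infinite rank need not occur.
\end{abstract}
\maketitle

\section{Introduction}

Once a central character is fixed, Block's classification of the simple
$\ssl_2$-modules \cite{Bl} has two parts. Those on which the Cartan element
$h$ has an eigenvector are weight modules and are easily listed. The others
are torsionfree over $\C[h]$. Localization puts them in bijection with the
simple modules over the skew group ring $\C(h)*\Z$, that is, with the
irreducible linear difference systems with rational coefficients. The
inverse map takes the socle. The same picture holds for generalized Weyl
algebras of rank one \cite{Ba,BO}.

For $\gl_n$ the role of $\C[h]$ passes to the Gelfand-Tsetlin subalgebra
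$\Gamma$. Futorny, Ovsienko and Saor\'{\i}n \cite{FOS} proposed to extend
Block's method by means of the torsion classes
$\cT_0\subseteq\cT_1\subseteq\cdots$, where $\cT_d$ consists of the modules
whose associated primes in $\Gamma$ have coheight at most $d$. They proved
that all associated primes of a simple module have the same coheight, which
we call the coheight of the module. The task is then to classify the simple
modules of each coheight.

Coheight zero is the case of Gelfand-Tsetlin modules \cite{DFO,FO}. It was
settled by Kamnitzer, Tingley, Webster, Weekes and Yacobi \cite{KTWWY} and
by Webster \cite{W1}. In positive coheight the closest result known to us is
the classification of simple weight $\ssl_3$-modules by Grantcharov, Hartwig
and Nguyen \cite{GHN}, where the difference equations are again in one
variable. Here we treat all $n$ and all coheights. The ground field is $\C$,
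and the algebras are the following.

\begin{setup}\label{setup}
Let $Q$ be a finite quiver without oriented cycles.
\begin{enumerate}
\item Each vertex $k$ carries a finite set $I_k$ and a nonzero polynomial
$p_k$ in one variable. Put $I=\bigsqcup_k I_k$, and call $k(i)=k$ the
\emph{colour} of $i\in I_k$. Let $n_{ij}$ be the number of arrows from
$k(i)$ to $k(j)$.
\item The group $G=\Lambda\rtimes W$, where $\Lambda=\Z^I$ and
$W=\prod_k\mathrm{Sym}(I_k)$, acts on $V=\C^I$ by affine maps. We write
$\tau_\lambda$ for translation by $\lambda$ and $\epsilon_i$ for the
standard basis. On $R=\C[x_i:i\in I]$ and on its fraction field $F$ the
action is $g(f)=f\circ g^{-1}$. Put $\Gamma=R^W$.
\item In the skew group ring $F*G$ put
\[
t_i^+=p_{k(i)}(x_i)\prod_{j\ne i}(x_i-x_j)^{n_{ij}}\,\tau_{-\epsilon_i},
\qquad
t_i^-=\prod_{j\ne i}(x_i-x_j)^{n_{ji}}\,\tau_{\epsilon_i}.
\]
The algebra $U$ is generated by $\Gamma$ and the elements
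\[
u_k^\pm=\sum_{i\in I_k}\ \prod_{j\in I_k\setminus\{i\}}(x_i-x_j)^{-1}\,t_i^\pm .
\]
\end{enumerate}
\end{setup}

All central quotients of $U(\gl_n)$ and of the finite $W$-algebras of type
$A$ have this form (Section~\ref{sec-app}). Since their simple modules have
central characters, nothing is lost by passing to these quotients.

For an irreducible closed subvariety $Y\subseteq V$, let $G_Y$ be its
stabilizer in $G$ and $W_Y$ the finite subgroup fixing it pointwise. Put
$H_Y=G_Y/W_Y$ and $L_Y=G_Y\cap\Lambda$. We call $Y$ a \emph{flat} if it is a
translate of the linear span of $L_Y$. A \emph{datum} $(Y,S,N)$ consists of:
\begin{itemize}
\item a flat $Y$, taken from a fixed set of representatives of the
$G$-orbits;
\item a simple Gelfand-Tsetlin module $S$ with weights in the image of $Ga$
in $V/W$, where $a$ is a fixed very general point of $Y$. These modules form
a finite set on which $H_Y/L_Y$ acts (Section~\ref{sec-standard}), and $S$
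is taken from a fixed set of representatives of the orbits;
\item an isomorphism class of simple modules $N$ over $\C(Y)*H_S$, where
$H_S$ is the stabilizer of $S$ in $H_Y$.
\end{itemize}
So $N$ is an irreducible system of difference equations in $\dim Y$
variables, equivariant under a finite group. Its \emph{rank} is
$\dim_{\C(Y)}N$. To each datum we attach an explicit \emph{standard module}
$\Delta(Y,S,N)$.

\begin{maintheorem}\label{thmA}
Let $U$ be as in Setup~\ref{setup}.
\begin{enumerate}
\item Every simple $U$-module is isomorphic to the socle of $\Delta(Y,S,N)$
for exactly one datum $(Y,S,N)$. Its coheight is $\dim Y$.
\item The socle of a standard module is zero or simple. It is simple
whenever $N$ has finite rank.
\end{enumerate}
\end{maintheorem}

The second theorem reads the basic invariants of a simple module off its
datum. The ring $\cD=\C[Y]*L_Y$ is the ring of differential operators on a
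torus of dimension $\dim Y$. Let $\gamma(N)$ be the least Gelfand-Kirillov
dimension of a nonzero $\cD$-submodule of $N$. We call a simple $U$-module
$M$ \emph{holonomic} if $\GK M=\frac12\GK(U/\Ann M)$.

\begin{maintheorem}\label{thmB}
Let $M$ be a simple $U$-module with datum $(Y,S,N)$. Then $\Ann M=\Ann S$,
and
\[
\GK M=\GK S+\gamma(N)-\dim Y,\qquad \GK(U/\Ann M)=2\GK S .
\]
Moreover, the following assertions are equivalent:
\begin{enumerate}
\item $M$ is holonomic;
\item $N$ has finite rank;
\item $M_{\mathbf p}$ has finite length over $\Gamma_{\mathbf p}$ for one,
or for every, $\mathbf p\in\Ass_\Gamma M$.
\end{enumerate}
\end{maintheorem}

\begin{maincorollary}\label{corC}
The map $(Y,S,N)\mapsto\Soc\Delta(Y,S,N)$ is a bijection from the data of
finite rank onto the isomorphism classes of simple holonomic $U$-modules.
\end{maincorollary}

For $\gl_2$ every datum has finite rank, and Corollary~\ref{corC} is Block's
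theorem. As in that theorem, the irreducible difference systems serve as
parameters and are not themselves listed. For simple modules that are not
holonomic, Theorem~\ref{thmA} gives a complete invariant, but we do not
determine which data of infinite rank occur. Some do not
(Example~\ref{ex-zero}).

Two points carry the proof of Theorem~\ref{thmA}. First, at the generic
point of $Y$ the algebra reduces to a skew group ring over a
finite-dimensional algebra, and no cocycle appears in its Clifford theory.
Second, one must produce a simple submodule. In one variable this follows
from a finite length theorem for finitely generated modules of finite rank
\cite{GHN}. That theorem fails in several variables, and we replace it by a
direct argument with lattice paths (Lemma~\ref{lem-ideal}).

Several ideas come from earlier work. Categories of weight spaces were
introduced in \cite{DFO}. The matrix algebra of Section~\ref{sec-matrix} is
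a flag order \cite{W1,We}, and when $Y$ is a point the analysis of
Section~\ref{sec-standard} is essentially that of \cite{KTWWY,W1}. The
growth statements in Theorem~\ref{thmB} are known for Gelfand-Tsetlin
modules \cite{KWWY,W2}. The step showing that $Y$ is linear parallels
Kitagawa's theorem on supports of the action of the centre of an enveloping
algebra \cite{Ki}. Lemma~\ref{lem-lattice} is a form of the Ore-Sato theorem
for systems, cf.\ \cite{LS,Sa}. Finally, simple $\gl_n$-modules can also be
described by twisted differential operators on the flag variety \cite{BB}.
That description does not display the action of $\Gamma$, and we do not use
it.

\section{A matrix algebra over $U$}\label{sec-matrix}

We first replace $U$ by a Morita equivalent algebra containing $R$. Fix a
total order on $I$. For $i\neq j$ of the same colour, let $s_{ij}\in W$ be
the transposition and $\partial_{ij}=(x_i-x_j)^{-1}(1-s_{ij})$. Let $\fd$ be
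the product of the $x_i-x_j$ over such pairs with $i<j$, and let
$e=|W|^{-1}\sum_{w\in W}w$. Recall that $R$ is free of rank $|W|$ over
$\Gamma$, and that the nil-Hecke algebra $\cH$, generated by $R$ and the
$\partial_{ij}$, satisfies
\begin{equation}\label{nilhecke}
\cH=\End_\Gamma(R)=R\,e\,\fd^{-1}R
\end{equation}
(see \cite[Chapter XI]{Ku}). Let $\cF\subseteq F*G$ be the algebra generated
by the $x_i$, the $\partial_{ij}$ and the $t_i^\pm$. It contains $\cH$,
hence $W$, and its natural action on $F$ preserves $R$.

\begin{proposition}\label{prop-morita}
We have $e\cF e=Ue\cong U$ and $\cF\cong\Mat_{|W|}(U)$. For every
$\cF$-module $M$ there is an isomorphism of $R$-modules
$M\cong R\otimes_\Gamma eM$.
\end{proposition}

\begin{proof}
By \eqref{nilhecke}, $\cH$ is a matrix algebra over $\Gamma$ with $e$ as a
diagonal matrix unit. This gives the last assertion and
$\cF\cong\Mat_{|W|}(e\cF e)$. It also shows that $e\cF e$ is generated by
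$\Gamma e$ and the spaces $e\cH t_i^\pm\cH e=e\fd^{-1}Rt_i^\pm e$.

Let $i\in I_k$, let $W_i$ be its stabilizer in $W$, and put
$\fd_i=\prod_{j\in I_k\setminus\{i\}}(x_i-x_j)$. The group $W_i$ commutes
with $t_i^\pm$, and averaging over it maps $\fd^{-1}R$ onto
$\fd_i^{-1}R^{W_i}=\fd_i^{-1}\Gamma[x_i]$. Hence $e\fd^{-1}Rt_i^\pm e$ is
spanned over $\Gamma$ by the elements
$\big(\sum_{j\in I_k}x_j^m\fd_j^{-1}t_j^\pm\big)e$ with $m\geq0$. For $m=0$
the sum is $u_k^\pm$. Taking the commutator with $\sum_{j\in I_k}x_j^2$
multiplies its $j$-th term by $1\pm2x_j$, so all these sums lie in $U$.
Finally, $U$ commutes with $e$, and $u\mapsto ue$ is injective on
$F*\Lambda$.
\end{proof}

The equivalence $M\mapsto eM$ respects annihilators, Gelfand-Kirillov
dimensions and coheights. We therefore work with $\cF$-modules, and use the
same name for corresponding modules.

For $u=\sum_g u_gg\in F*G$ and $C\subseteq G$, put $u_C=\sum_{g\in C}u_gg$.
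For an irreducible closed subvariety $Z\subseteq V$, let $\fp_Z\subset R$ be
its ideal and $\cO_Z$ the local ring of $R$ at $\fp_Z$. By taking norms,
denominators in $\cO_Z$ can always be chosen $W_Z$-invariant.

\begin{lemma}\label{lem-sep}
Let $u\in F*G$ and $C=gW_Z$. There is $f\in R^{W_Z}\setminus\fp_Z$ such that
$u_Cf=g(f)u_C$ belongs to the bimodule $RuR$.
\end{lemma}

\begin{proof}
Let $R\otimes\cO_Z$ act on $F*G$ by left and right multiplication. On $g_1F$
it acts through the character $a\otimes b\mapsto g_1^{-1}(a)b$. If
$g_1W_Z\neq g_2W_Z$, then $g_1^{-1}(a)-g_2^{-1}(a)$ is a unit of $\cO_Z$ for
some coordinate $a$, so the kernels of the two characters are coprime. By
the Chinese remainder theorem $u_C\in Ru\cO_Z$. Now clear denominators.
\end{proof}

Let $|\lambda|=\sum_i|\lambda_i|$ for $\lambda\in\Lambda$, and $|g|=|g(0)|$
for $g\in G$. Let $\cF_r$ be the span of the words of length at most $r$ in
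the generators of $\cF$. Put
\[
D_r=\prod_{i<j,\ k(i)=k(j)}\ \prod_{m=-r}^{r}(x_i-x_j+m).
\]

\begin{lemma}\label{lem-poles}
If $u\in\cF_r$, then $u_g=0$ for $|g|>r$, and every $D_ru_g$ is a polynomial
of degree $O(r)$.
\end{lemma}

\begin{proof}
Expanding a word gives the first claim. It also shows that $u_g$ is a
rational function of degree at most $O(r)$ with poles only on $D_r=0$. It
remains to see that these poles are simple. Let $\alpha$ be a linear factor
of $D_r$ and $Z$ its zero set, so that $W_Z=\{1,s\}$ with
$s(\alpha)=-\alpha$. Lemma~\ref{lem-sep}, applied to $g^{-1}Z$, gives
$f\in R\setminus\fp_Z$ with $f(u_g+u_{sg}s)g\in\cF$. Thus $f(u_g+u_{sg}s)$
preserves $R$. Applying it to $1$ and to $\alpha$, we find that $u_g+u_{sg}$
and $\alpha(u_g-u_{sg})$ lie in $\cO_Z$.
\end{proof}

\section{Localization along an orbit of subvarieties}\label{sec-loc}

Let $\Omega$ be a $G$-orbit of irreducible closed subvarieties of $V$ of
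dimension $d$. For $Z,Z'\in\Omega$ write $u_{Z,Z'}=u_{\{g:\,gZ=Z'\}}$. Let
$\cF(Z,Z')$ be the right $\cO_Z$-module generated by the $u_{Z,Z'}$ with
$u\in\cF$. By Lemma~\ref{lem-sep} it is spanned by the fractions
\begin{equation}\label{fractions}
uf^{-1}=g(f)^{-1}u,
\end{equation}
where $gZ=Z'$, the element $u\in\cF$ is supported in $gW_Z$, and
$f\in R^{W_Z}\setminus\fp_Z$. A product of composable fractions is again
such a fraction. So the $\cF(Z,Z')$ are the morphism spaces of a category
$\cF_\Omega$ with set of objects $\Omega$, and
\begin{equation}\label{decomp}
\cO_{Z'}\otimes_R\cF=\cO_{Z'}\cF=\bigoplus_{Z\in\Omega}\cF(Z,Z').
\end{equation}

\begin{definition}
An $\cF_\Omega$-module $X=(X_Z)_{Z\in\Omega}$ is \emph{discrete} if every
element of $X_Z$ is killed by a power of $\fp_Z$. In that case $\Delta(X)$
denotes the $\cF$-module $\bigoplus_ZX_Z$, on which $u$ acts by the matrix
$(u_{Z,Z'})$.
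\end{definition}

For an $\cF$-module $M$ put $M_Z=\cO_Z\otimes_RM$ and
$M_\Omega=(M_Z)_{Z\in\Omega}$.

\begin{proposition}\label{prop-loc}
The following assertions hold.
\begin{enumerate}
\item $M\mapsto M_\Omega$ is an exact functor to $\cF_\Omega$-modules, and
$\Delta(X)_\Omega=X$ for discrete $X$. If $M\in\cT_d$, then $M_\Omega$ is
discrete and the natural map $M\to\Delta(M_\Omega)$ is $\cF$-linear.
\item If $X$ is simple and discrete, then $M_\Omega=X$ for every nonzero
submodule $M\subseteq\Delta(X)$. The socle of $\Delta(X)$ is zero or simple.
\item Every simple $\cF$-module is the socle of $\Delta(X)$ for a unique
orbit $\Omega$ and a unique simple discrete $\cF_\Omega$-module $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Localize the action map $\cF\otimes_RM\to M$ at $Z'$. By \eqref{decomp}
we obtain maps $\cF(Z,Z')\otimes_{\cO_Z}M_Z\to M_{Z'}$ such that the image
of $um$ in $M_{Z'}$ is $\sum_Zu_{Z,Z'}(m/1)$. The fraction \eqref{fractions}
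sends $m/f_1$, with $f_1$ invariant under $W_Z$, to $um/g(ff_1)$. This shows
that the maps are compatible with composition. The primes $\fp_Z$,
$Z\in\Omega$, are pairwise incomparable, whence $\Delta(X)_Z=X_Z$. If
$M\in\cT_d$ and $m\in M$ has nonzero image in $M_Z$, then $\fp_Z$ is one of
the finitely many minimal primes over the annihilator of $m$. This gives the
remaining claims.

(2) Each nonzero element of $\Delta(X)$ has nonzero image in some $X_Z$, so
$M_\Omega=X$ by simplicity. For two nonzero submodules, exactness gives
$(M\cap M')_\Omega=X$. Hence $M\cap M'\neq0$.

(3) Let $M$ be simple. The bimodule $RuR\subseteq\sum_gRu_gg$ is finitely
generated on both sides for every $u\in\cF$. By \cite[Theorem 3.2]{FOS}, all
associated primes of $M$ in $R$ therefore have the same coheight $d$, and
$M\in\cT_d$. Choose one of them, $\fp_Y$, and put $\Omega=GY$. The map
$M\to\Delta(M_\Omega)$ is nonzero, hence injective. If
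$0\neq X'\subseteq M_\Omega$, then $(M\cap\Delta(X'))_\Omega=X'$. So
$M\subseteq\Delta(X')$ and $X'=M_\Omega$. Thus $M_\Omega$ is simple and $M$
is the socle of $\Delta(M_\Omega)$. Conversely, if $M=\Soc\Delta(X)$, then
any associated prime of $M$ determines $\Omega$, and $X=M_\Omega$ by (2).
\end{proof}

\begin{remark}
Let $\Omega$ run over all orbits of dimension $d$. By (1), the functor
$M\mapsto(M_\Omega)_\Omega$ on $\cT_d$ is exact, has kernel $\cT_{d-1}$, and
has a fully faithful right adjoint. So the simple discrete modules are the
simple objects of the quotient category $\cT_d/\cT_{d-1}$ \cite{Ga}. The
next section lists all of them.
\end{remark}

\section{The standard modules}\label{sec-standard}

Let $Y\in\Omega$; we do not yet assume that $Y$ is a flat. Write $i\sim j$
if $x_i-x_j$ is an integer constant on $Y$. The equivalence classes will be
called \emph{classes}. After translating $Y$ by an element of $\Lambda$, we
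may and do assume that $x_i=x_j$ on $Y$ whenever $i\sim j$. Then
\[
W_Y=\{w\in W: w(i)\sim i\text{ for all }i\}.
\]
A class is \emph{fixed} if its coordinates $x_i$ take a constant value
$\kappa_i$ on $Y$, and \emph{moving} otherwise. For a moving class $C$ put
$z_C=|C|^{-1}\sum_{i\in C}x_i$, and $y_i=x_i-z_C$ for $i\in C$. For $i$ in a
fixed class put $y_i=x_i-\kappa_i$. Then $R=R'\otimes R''$, where $R'$ is
generated by the $y_i$ and $R''$ by the $z_C$. The $y_i$ vanish on $Y$. We
grade $R'$ by $\deg y_i=1$.

Let $h=\tau_\lambda w\in G_Y$, so that $h(x_i)=x_{w(i)}-\lambda_{w(i)}$.
Since $h$ preserves $\fp_Y$, the permutation $w$ permutes the classes and
$\lambda$ is constant on each class. For the same reason $w$ preserves each
fixed class and $\lambda$ vanishes on it. Therefore
\begin{equation}\label{haction}
h(y_i)=y_{w(i)}.
\end{equation}
The elements of $G_Y$ whose linear part is increasing on every set
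$C\cap I_k$ form a complement $H$ to $W_Y$. We identify $H$ with $H_Y$, and
put
\[
L=L_Y\subseteq H,\qquad E=\C(Y),\qquad\cO=\cO_Y,\qquad\cO^\circ=\cO^{W_Y}.
\]
The ring $\cO^\circ$ is a localization of $R^{W_Y}=(R')^{W_Y}\otimes R''$.
It is local with residue field $E$, and $\cO=\cO^\circ R'$.

Since $W\subset\cF$, every object of $\cF_\Omega$ is isomorphic to some
$Y-\mu$ with $\mu\in\Lambda$. Hence $\cF_\Omega$ is equivalent to the
category $\cB$ with set of objects $\Lambda$ and morphisms
\[
\cB(\mu,\nu)=\tau_\nu\,\cF(Y-\mu,Y-\nu)\,\tau_\mu^{-1}\subseteq F*G_Y .
\]
For $\nu=\mu\pm\epsilon_i$ the element $\tau_\nu t_i^\pm\tau_\mu^{-1}$ is a
polynomial. The product of those of its linear factors that vanish on $Y$ is
\begin{equation}\label{rho}
\rho_i^+(\nu)=y_i^{\,b}\prod_{j}(y_i-y_j)^{n_{ij}},\qquad
\rho_i^-(\nu)=\prod_{j}(y_i-y_j)^{n_{ji}}.
\end{equation}
Here $j\ne i$ runs over the indices with $j\sim i$ and $\nu_j=\nu_i$. The
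exponent $b$ is the multiplicity of $\kappa_i-\nu_i$ as a root of $p_{k(i)}$
if the class of $i$ is fixed, and is $0$ otherwise.

\begin{definition}\label{def-A}
Let $\cA$ be the $\C$-linear category with set of objects $\Lambda$ whose
morphism spaces $\cA(\mu,\nu)\subseteq F*W_Y$ are generated under
multiplication by:
\begin{enumerate}
\item[(a)] $f:\mu\to\mu$ for $f\in R'$, and $w:\mu\to w\mu$ for $w\in W_Y$;
\item[(b)] $\partial_{ij}:\mu\to\mu$, when $s_{ij}\in W_Y$ and
$\mu_i=\mu_j$;
\item[(c)] $\rho_i^\pm(\nu):\mu\to\nu$, when $\nu=\mu\pm\epsilon_i$.
\end{enumerate}
\end{definition}

By \eqref{haction} and the remarks before it,
$h\cA(\mu,\nu)h^{-1}=\cA(h\mu,h\nu)$ for $h\in G_Y$. Let $\fd_Y$ be the
product of the factors of $\fd$ that vanish on $Y$. By \eqref{nilhecke} for
the group $W_Y$, each $\cA(\mu,\nu)$ is a graded $R'$-submodule of
\[
\Xi=\bigoplus_{w\in W_Y}\fd_Y^{-1}R'w .
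\]
For $u\in\cF$ and $g,g'\in G$ we put $u[g,g']=(g'ug^{-1})_{W_Y}$.

\begin{proposition}\label{prop-B}
We have $u[g,g']\in\cO^\circ\cA(g(0),g'(0))$, and
\[
\cB(\mu,\nu)=\bigoplus_{h\in H}\cO^\circ\cA(h\mu,\nu)\,h .
\]
\end{proposition}

\begin{proof}
We have $(u'u)[g,g'']=\sum_{g'\in W_Y\backslash G}u'[g',g'']\,u[g,g']$, so it
suffices to prove the first claim when $u$ is a generator of $\cF$. The set
of generators is stable under conjugation by $W$, so we may take
$g=\tau_\mu$. As $u[g,wg']=w\,u[g,g']$ for $w\in W_Y$, it is enough to treat
one $g'$ in each coset $W_Yg'$ for which $u[g,g']\neq0$.

For $u=x_i$ the claim is clear. For $u=t_i^\pm$ take $g'=\tau_\nu$ with
$\nu=\mu\pm\epsilon_i$; the result is $\rho_i^\pm(\nu)$ times a unit of
$\cO$. For $u=\partial_{ij}$ put $\alpha=x_i-x_j-\mu_i+\mu_j$. If $\alpha$
vanishes on $Y$, there is one coset, and $u[g,g]$ is the generator (b).
Otherwise there are two, represented by $g$ and $gs_{ij}$. Both elements
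send $0$ to $\mu$, and both give $\alpha^{-1}\in\cO$.

The right-hand sides in the second claim form a category whose endomorphism
rings contain $\cO$. The inclusion $\subseteq$ now follows from
\[
(\tau_\nu u\tau_\mu^{-1})_{G_Y}=\sum_{h\in H}u[h\tau_\mu,\tau_\nu]\,h .
\]
Conversely, $\cB$ contains $\cO$, and we have just seen that it contains the
generators (b) and (c). For $h=\tau_\lambda w\in G_Y$ we have
$h=\tau_{h\mu}w\tau_\mu^{-1}\in\cB(\mu,h\mu)$.
\end{proof}

Next we reduce to finitely many objects. Choose an integer $m_0\geq0$ such
that $p_{k(i)}(\kappa_i-m)\neq0$ for all $i$ in fixed classes and all
integers $m$ with $|m|>m_0$. Two elements of $\Lambda$ lie in the same
\emph{chamber} if they give the same sign ($-$, $0$ or $+$) to each of the
following functions of $\mu$:
\[
\mu_i-\mu_j\quad(i\sim j),\qquad
\mu_i-m\quad(i\text{ in a fixed class},\ m\in\Z,\ |m|\le m_0).
\]
There are finitely many chambers. They are permuted by $G_Y$, and each is
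stable under $L$. A \emph{cluster} of $\mu$ of \emph{level} $m$ is a
nonempty set $\{i\in C:\mu_i=m\}$, where $C$ is a class.

\begin{lemma}\label{lem-chamber}
Let $\mu$ and $\nu$ lie in the same chamber. Then $1\in\cA(\mu,\nu)$.
Moreover, there is a product $T$ of $|\mu-\nu|$ elements $t_i^\pm$ such that
$\tau_\nu T\tau_\mu^{-1}$ is a polynomial outside $\fp_Y$. Up to a scalar,
this polynomial is a product of factors $x_i+\alpha$ and $x_i-x_j+\alpha$
with $\alpha\in\C$.
\end{lemma}

\begin{proof}
It is enough to join $\mu$ to $\nu$ by $|\mu-\nu|$ steps $\pm\epsilon_i$ at
each of which \eqref{rho} equals $1$. The coordinatewise maximum of $\mu$
and $\nu$ lies in their chamber, so we may assume that $\mu\le\nu$ or
$\mu\ge\nu$.

Suppose that $\mu\le\nu$. In a class on which they differ, take the highest
cluster $J$ of $\mu$ on which they differ, and let $m$ be its level. The
level $m+1$ of this class is empty, and $|m+1|>m_0$ if the class is fixed.
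Raise the elements of $J$ to level $m+1$ one at a time, raising $i$ before
$j$ whenever $n_{ij}>0$. This is possible because $Q$ has no oriented
cycles. Every step has $\rho_i^+=1$, and the end point is in the same
chamber, so we conclude by induction. If $\mu\geq\nu$, lower the lowest
cluster on which they differ, in the opposite order.
\end{proof}

Thus $\cA(\mu,\nu)$ depends only on the chambers $c,c'$ of $\mu,\nu$, and we
denote it by $\cA(c,c')$. Let $\fm$ be the ideal of $(R')^{W_Y}$ spanned by
the elements of positive degree. Form the algebras
\[
\widetilde A=\bigoplus_{c,c'}\cA(c,c'),\qquad A=\widetilde A/\fm\widetilde A .
\]
Since $\Xi$ is finitely generated over $(R')^{W_Y}$, the algebra $A$ is
finite-dimensional. The group $H$ acts on it, and $L$ acts trivially by
\eqref{haction}.

\begin{lemma}\label{lem-cocycle}
Let $S$ be a simple $A$-module and $H_S\subseteq H$ the stabilizer of its
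isomorphism class. There is a linear action of $H_S/L$ on $S$ compatible
with its action on $A$.
\end{lemma}

\begin{proof}
The ring $R'$, the group $W_Y$, the lattice $\Lambda$ and the set of
chambers all factor over the classes. The category $\cA$ is generated by
morphisms involving a single class, and those involving different classes
commute. Hence $A=\bigotimes_CA_C$. For a moving class, $A_C$ depends only
on the numbers $|C\cap I_k|$. We identify two moving classes with the same
numbers by the bijection that is increasing on each colour. Then $H$ acts
trivially on the fixed factors and permutes the moving ones.

Write $S=\bigotimes_CS_C$, choosing the factors so that isomorphic simple
modules over identified algebras are equal. Then $H_S$ acts on $S$ by
permuting equal tensor factors.
\end{proof}

We always use this action. For an $E*H_S$-module $N$, let $H_S$ act
diagonally on $S\otimes_\C N$, and put
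\[
X(S,N)=\big((E\otimes A)*H\big)\otimes_{(E\otimes A)*H_S}(S\otimes_\C N).
\]

\begin{theorem}\label{thm-local}
The simple discrete $\cF_\Omega$-modules correspond bijectively to the
simple $(E\otimes A)*H$-modules. These are the $X(S,N)$, each occurring
once, where $S$ runs over representatives of the $H$-orbits of simple
$A$-modules and $N$ over the simple $E*H_S$-modules.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop-B}, Lemma~\ref{lem-chamber} and the flatness of
$\cO^\circ$ over $(R')^{W_Y}$, the modules over $\cB$ are the modules over
the ring
\[
B=\big(\cO^\circ\otimes_{(R')^{W_Y}}\widetilde A\big)*H .
\]
Let $\fn$ be the maximal ideal of $\cO^\circ$. The radical of $\fn\cO$ is
$\fp_Y\cO$, so a module is discrete exactly when each element is killed by a
power of $\fn$. Since $\fn B=B\fn$, the elements killed by $\fn$ form a
submodule. The simple discrete modules are therefore the simple modules over
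$B/\fn B=(E\otimes A)*H$.

The radical of $A$ generates a nilpotent ideal of this ring, with quotient
$\big(\prod_SE\otimes\End_\C S\big)*H$. The group $H$ permutes the factors,
so this quotient is Morita equivalent, by induction, to the product of the
rings $(E\otimes\End_\C S)*H_S$ over representatives $S$. By
Lemma~\ref{lem-cocycle} the last ring is isomorphic to
$\End_\C S\otimes(E*H_S)$.
\end{proof}

\begin{definition}
The \emph{standard module} is $\Delta(Y,S,N)=\Delta(X(S,N))$.
\end{definition}

We record its explicit form. Write $X=X(S,N)=\bigoplus_cX_c$, with one
summand for each chamber, and put $X_\mu=X_c$ for $\mu\in c$. We use the
same notation for $S$. The equivalence with $\cB$ identifies $X_\mu$ with
the summand $\Delta_{Y-\mu}$ of $\Delta=\Delta(Y,S,N)$. For $g=\tau_\mu w$,
composing with the action of $w^{-1}$ gives an isomorphism
$\iota_g:X_{g(0)}\to\Delta_{g^{-1}Y}$. By construction,
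\begin{equation}\label{action}
\iota_{hg}(h\xi)=\iota_g(\xi)\quad(h\in G_Y),\qquad
u\,\iota_g(\xi)=\sum_{g'\in W_Y\backslash G}\iota_{g'}\big(u[g,g']\,\xi\big).
\end{equation}
Here $u[g,g']$ acts through its image in $E\otimes A$.

It remains to interpret $S$ as in the Introduction. Call $a\in Y$ \emph{very
general} if $a_i-a_j\notin\Z$ for $i\not\sim j$, and $p_{k(i)}$ has no root
in $a_i+\Z$ for $i$ in a moving class. Such points exist because $\C$ is
uncountable.

\begin{corollary}\label{cor-GT}
Let $a\in Y$ be very general. There is a bijection $S\mapsto S(a)$ from the
simple $A$-modules to the simple Gelfand-Tsetlin modules with weights in
$Ga$. The generalized weight space of $S(a)$ at $a-\mu$ is $S_\mu$.
\end{corollary}

\begin{proof}
Apply the constructions above to the variety $\{a\}$. It has the same
classes as $Y$, and its stabilizer is $W_Y$. By \eqref{rho},
Definition~\ref{def-A} yields for $\{a\}$ the category $R''\otimes\cA$. Its
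reduction modulo the maximal ideal of $R^{W_Y}$ at $a$ is $\cA/\fm\cA$. So
the simple discrete $\cF_{Ga}$-modules are the simple $A$-modules. A
Gelfand-Tsetlin module is the direct sum of its localizations at points, so
$\Delta$ identifies these with the simple Gelfand-Tsetlin modules with
weights in $Ga$.
\end{proof}

\section{Difference systems and the existence of socles}\label{sec-socle}

In the next three statements $P=\C[s_1,\dots,s_d]$, its fraction field is
$E$, and $L=\Z^d$ acts by translations. Let $\Sigma\subset L$ consist of the
standard basis vectors and their negatives. A \emph{rational hyperplane} is
the zero set of $\ell+\alpha$, where $\ell$ is a nonzero linear form with
integer coefficients and $\alpha\in\C$. A nonzero polynomial is
\emph{special} if it is a scalar times a product of such factors.

\begin{lemma}\label{lem-lattice}
Let $N$ be an $E*L$-module of finite rank. There are a finitely generated
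$P$-submodule $N^0$ spanning $N$ and a special polynomial $b$ such that
$bN^0\subseteq\tau_\sigma N^0$ for all $\sigma\in\Sigma$.
\end{lemma}

\begin{proof}
Let $N^1$ be the $P$-span of a basis of $N$, and $N^1_Z\subseteq N$ its
localization at an irreducible hypersurface $Z$. Call $Z$ \emph{bad} if
$\tau_\sigma(N^1_Z)\neq N^1_{Z+\sigma}$ for some $\sigma\in\Sigma$. Only
finitely many hypersurfaces are bad.

Consider the $L$-orbit of a bad $Z$ which is not a rational hyperplane. Its
stabilizer $L_Z$ has corank at least $2$, because $Z$ is stable under the
complex span of $L_Z$. We regard the orbit as the Cayley graph of $L/L_Z$
with respect to $\Sigma$. An abelian group of rank at least $2$ has one end.
So after the bad vertices are removed, one connected component contains all
but finitely many vertices.

Represent finitely many generators of $L_Z$ by words in $\Sigma$. Choose
$Z_0$ in the large component so that the corresponding loops at $Z_0$ avoid
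the bad vertices. Then $N^1_{Z_0}$ is stable under $L_Z$, and we may define
$N^0_{Z_0+\lambda}=\tau_\lambda(N^1_{Z_0})$ for $\lambda\in L$. On the large
component this agrees with $N^1_{Z_0+\lambda}$.

On all other orbits put $N^0_Z=N^1_Z$, and let $N^0=\bigcap_ZN^0_Z$. We have
changed finitely many local lattices, so
$fN^1\subseteq N^0\subseteq f^{-1}N^1$ for some nonzero $f\in P$. The
equality $N^0_Z=\tau_\sigma(N^0_{Z-\sigma})$ now fails only at finitely many
rational hyperplanes. A high power of the product of their equations will
serve as $b$.
\end{proof}

\begin{lemma}\label{lem-ideal}
Let $f$ be special. There is a nonzero $\psi\in P$ which belongs to every
nonzero ideal $J\subseteq P$ such that
\begin{equation}\label{stable}
\varphi\in J,\ \sigma\in\Sigma\quad\Longrightarrow\quad
f(s)\varphi(s+\sigma)\in J .
\end{equation}
\end{lemma}

\begin{proof}
The kernels of the linear parts $\ell$ of the factors of $f$ cut
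$\mathbb R^d$ into finitely many open cones. In each cone $K$ choose $d$
linearly independent vectors of $L$. For each of them choose a path from $0$
to it with steps in $\Sigma$. A \emph{$K$-path} is a concatenation of these
paths. The end points of the $K$-paths are Zariski dense in $\C^d$.

There are $\varepsilon,C>0$ with the following property. If
$0=\lambda_0,\lambda_1,\dots$ are the vertices of a $K$-path, then
$\pm\ell(\lambda_t)\geq\varepsilon t-C$, where $\pm$ is the sign of $\ell$
on $K$. Consequently there is an integer $t_0$, depending only on these
choices, such that
\begin{equation}\label{escape}
f(y+\lambda_t)\neq0\quad\text{whenever } y\in\C^d,\
\operatorname{Re}y\in\overline K,\ t\geq t_0 .
\end{equation}
Indeed, each factor of $f$ then has nonzero real part at $y+\lambda_t$. Put
$\psi=\prod_{|\lambda|\le t_0}f(s+\lambda)^{t_0}$.

Let $J$ satisfy \eqref{stable}, let $0\neq\varphi\in J$, and let $y\in\C^d$.
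Choose $K$ with $\operatorname{Re}y\in\overline K$, and a $K$-path
$\lambda_0,\dots,\lambda_r$ with $\varphi(y+\lambda_r)\neq0$. Iterating
\eqref{stable} gives
\[
\varphi(s+\lambda_r)\prod_{t<r}f(s+\lambda_t)\in J .
\]
The first factor is a unit at $y$, and by \eqref{escape} so are those with
$t\geq t_0$. The product of the others divides $\psi$. Hence $\psi$ lies in
the localization of $J$ at every point $y$, and so $\psi\in J$.
\end{proof}

\begin{proposition}\label{prop-socle}
Let $N\neq0$ be an $E*L$-module of finite rank, and let $q_\sigma$,
$\sigma\in\Sigma$, be special polynomials. Consider the $P$-submodules of
$N$ that span $N$ and are stable under all the $q_\sigma\tau_\sigma$. Their
intersection is nonzero.
\end{proposition}

\begin{proof}
Take $N^0$ and $b$ from Lemma~\ref{lem-lattice}, and put
$f=b\prod_\sigma q_\sigma$. For such a submodule $M$, the ideal
$J=\{\varphi\in P:\varphi N^0\subseteq M\}$ is nonzero. If $\varphi\in J$,
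then
\[
f\,\tau_\sigma(\varphi)N^0\subseteq q_\sigma\tau_\sigma(\varphi N^0)
\subseteq M .
\]
So $J$ satisfies \eqref{stable}. By Lemma~\ref{lem-ideal} we have
$\psi N^0\subseteq M$, with $\psi$ independent of $M$.
\end{proof}

\subsection{Proof of Theorem A}\label{sub-A}
By Proposition~\ref{prop-loc} and Theorem~\ref{thm-local}, every simple
module is the socle of exactly one $\Delta=\Delta(Y,S,N)$, where for the
moment $Y$ is any irreducible variety. Its coheight is $\dim Y$, and each
such $\Delta$ has zero or simple socle. Corollary~\ref{cor-GT} identifies
$S$ with a Gelfand-Tsetlin module.

Suppose that $\Soc\Delta\neq0$. The division algebra $\End(N)$ acts on
$\Delta$, hence on its socle. By Dixmier's lemma, a simple module of
countable dimension over $\C$ has only scalar endomorphisms. Therefore
\begin{equation}\label{schur}
\End_{E*H_S}(N)=\C .
\end{equation}
The field $E^{H_S}$ is central in $E*H_S$, so it equals $\C$, and so does
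its finite extension $E^L$. Every linear form vanishing on $L$ is thus
constant on $Y$. Since $Y$ is stable under $L$, it is a flat. This proves
(1).

Now let $Y$ be a flat and let $N$ have finite rank. Choose $\mu$ with
$X_\mu\neq0$, and put
\[
N'=\{\xi\in X_\mu:\fp_Y\xi=0\}\subseteq X_\mu=\Delta_{Y-\mu}.
\]
This is a nonzero $E*L$-module of finite rank. For $\lambda\in L$, apply
Lemma~\ref{lem-chamber} to $\mu$ and $\mu-\lambda$. We obtain
$T_\lambda\in\cF$ with
\begin{equation}\label{Tlambda}
\tau_\mu T_\lambda\tau_\mu^{-1}=q_\lambda\tau_\lambda ,
\end{equation}
where $q_\lambda\in R$ restricts to a special polynomial on $Y$. So
$T_\lambda$ preserves $N'$ and acts on it as $q_\lambda\tau_\lambda$.

Let $M$ be a nonzero submodule of $\Delta$. Then $M\cap N'$ is a
$\C[Y]$-submodule of $N'$ stable under these operators. It spans $N'$,
because $(\Delta/M)_{Y-\mu}=0$ by Proposition~\ref{prop-loc}(2). By
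Proposition~\ref{prop-socle}, the intersection of all nonzero submodules of
$\Delta$ is nonzero. It is a simple submodule, which proves (2). \qed

\medskip
The hypothesis of finite rank cannot be dropped.

\begin{example}\label{ex-zero}
For every flat $Y$ of dimension $d\geq2$ and every $S$ there is a datum
$(Y,S,N)$ whose standard module has zero socle.
\end{example}

\begin{proof}
Identify $E$ with $\C(s_1,\dots,s_d)$ and $L$ with $\Z^d$. Let $\Z^{d-1}$
act on $E$ by translating $s_1,\dots,s_{d-1}$, except that the first
translation is followed by multiplication by $s_1-s_d^2$. The conjugates of
this simple $E*\Z^{d-1}$-module under the last factor $\Z$ are pairwise
non-isomorphic, since the divisors $s_1=(s_d+m)^2$, $m\in\Z$, lie in
distinct $\Z^{d-1}$-orbits. Hence the induced $E*L$-module is simple, and
its endomorphism ring contains $\C(s_d)$.

Inducing further to $E*H_S$ gives a module of finite length with an
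infinite-dimensional endomorphism ring. One of its composition factors $N$
must then violate \eqref{schur}.
\end{proof}

\section{Annihilators and growth}\label{sec-growth}

In this section $M$ is a simple $\cF$-module with datum $(Y,S,N)$. We put
$d=\dim Y$ and $X=X(S,N)$, and fix a very general point $a\in Y$.

\begin{proposition}\label{prop-ann}
$\Ann M=\Ann S(a)$.
\end{proposition}

\begin{proof}
If $u$ kills $M$, then so does $RuR$. By Lemma~\ref{lem-sep} and the
equality $M_\Omega=X$, every $u[g,g']$ kills $X_{g(0)}$. The converse
follows from \eqref{action}. For $h\in H$ we have
\[
h\,u[g,g']\,h^{-1}=u[hg,hg'],
\]
and $X$ is the sum of the $H$-translates of $S\otimes N$. Hence $u$ kills
$M$ if and only if all the $u[g,g']$ have zero image in $E\otimes\End_\C S$.

These images are matrix-valued rational functions on $Y$.
Proposition~\ref{prop-B} for the variety $\{a\}$ shows that they are regular
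at $a$. By \eqref{action} for $\{a\}$, the element $u$ kills $S(a)$ if and
only if they all vanish at $a$. The family of these functions is stable
under translation by $L$, and $a+L$ is dense in $Y$. So the two conditions
agree.
\end{proof}

Let $\mu$ lie in a chamber $c$. Call a cluster of $\mu$ \emph{free} if its
class is moving or its level $m$ satisfies $|m|>m_0$. Let $\Lambda_c$ be the
lattice spanned by the indicator vectors of the free clusters. Then
\[
L\subseteq\Lambda_c,\qquad c\subseteq\mu+\Lambda_c .
\]
Moreover, $\Lambda_c$ has a basis of vectors $\beta$ with
$c+\beta\subseteq c$. Namely, to a free cluster of level $m$ in a class $C$
attach the indicator vector of $\{i\in C:\mu_i\geq m\}$; if $C$ is fixed and
$m<-m_0$, take instead minus that of $\{i\in C:\mu_i\le m\}$. Let
$\Lambda_c^+$ be the monoid generated by this basis.

Let $d_S$ be the largest rank of $\Lambda_c$ among the chambers with
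$S_c\neq0$. Replacing $S$ by $X$ gives the same number. It is the dimension
of the Zariski closure of $\{\mu:S_\mu\neq0\}$, so it does not change when
$Y$ is replaced by $\{a\}$.

\begin{lemma}\label{lem-denom}
There are $\phi_r\in R^{W_Y}\setminus\fp_Y$ with the following property. If
$u\in\cF_r$ and $|g|,|g'|\le r$, then $\phi_r\,u[g,g']$ belongs to
$R''\otimes\cA(g(0),g'(0))$ and has degree $O(r)$ in the variables $z_C$.
\end{lemma}

\begin{proof}
Let $\phi_r$ be the product of the $W_Y$-conjugates of $D_{2r}/\fd_Y$. The
coefficients of $u[g,g']$ have the form $g'(u_{g_1})$, and $g'(D_r)$ divides
$D_{2r}$. By Lemma~\ref{lem-poles}, $\phi_r\,u[g,g']$ lies in
$R''\otimes\Xi$ and has degree $O(r)$.

By Proposition~\ref{prop-B}, its class in
$R''\otimes\big(\Xi/\cA(g(0),g'(0))\big)$ is killed by some
$f\in R^{W_Y}\setminus\fp_Y$. This module is free over $R''$ and graded by
the degree in the $y_i$. The component of $f$ of degree zero is a nonzero
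element of $R''$, so $f$ acts injectively. Hence the class is zero.
\end{proof}

\begin{proposition}\label{prop-gk}
$\GK M=d_S+\gamma(N)-d$. In particular $\GK S(a)=d_S$.
\end{proposition}

\begin{proof}
Let $\cD_r\subset\cD$ be spanned by the $f\tau_\lambda$ with $\deg f\le r$
and $|\lambda|\le r$. As a $\cD$-module, $X$ is a finite direct sum of
twists of $N$ by elements of $H$. So $\gamma(N)$ is also the least
Gelfand-Kirillov dimension of a nonzero $\cD$-submodule of $X$. The actions
of $A$ and $\cD$ on $X$ commute. Since $M$ is simple, $\GK M$ is the degree
of growth of $\dim\cF_rv$ for any nonzero $v\in M$.

\emph{Upper bound.} Choose $\mu$ and $0\neq\xi\in X_\mu$ with
$\GK\cD\xi=\gamma(N)$, and put $g=\tau_\mu$. After multiplying $\xi$ by an
element of $R^{W_Y}\setminus\fp_Y$, we may assume that $v=\iota_g(\xi)$ lies
in $M$. Let $X^0$ be the finite-dimensional space $\sum_hAh\xi$, where $h$
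runs over representatives of $H/L$. Then $\GK\cD X^0=\gamma(N)$.

Let $u\in\cF_r$. By \eqref{action}, the component of $uv$ in
$\Delta_{g'^{-1}Y}$ is
\[
\iota_{g'}\Big(\sum_{h\in H}u[hg,g']\,h\xi\Big).
\]
For each summand $\Delta_{g'^{-1}Y}$ on which $\cF_rv$ has nonzero
projection, we can choose $g'$ with $|g'|=O(r)$. Then only terms with
$|h|=O(r)$ contribute. By Lemma~\ref{lem-denom}, the projection is contained
in $\iota_{g'}(\phi_{r'}^{-1}\cD_{r''}X^0)$ for suitable $r',r''=O(r)$.

The summand is determined by the linear part of $g'$ and by $g'(0)$ modulo
$L$, and $X_{g'(0)}\neq0$. So there are $O(r^{d_S-d})$ such summands. Thus
$\dim\cF_rv\le O(r^{d_S-d})\dim\cD_{r''}X^0$.

\emph{Lower bound.} Choose a chamber $c$ with $X_c\neq0$ and $\Lambda_c$ of
rank $d_S$. Take $\mu\in c$ and $0\neq v\in M\cap N'$, with $N'$ as in
\S\ref{sub-A}. The linear parts of the nonconstant factors of all the
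$q_\lambda|_Y$ in \eqref{Tlambda} belong to one finite set of integral
linear forms on $L$. Choose a basis $\lambda_1,\dots,\lambda_d$ of $L$
inside one of the open cones cut out by these forms. (Start with a primitive
vector $\lambda_1$ of the cone, complete it to a basis, and add large
multiples of $\lambda_1$ to the other vectors.)

A vector $\lambda\in L$ with $|\lambda|\le r$ is reached by $O(r)$ steps
$+\lambda_j$ followed by $O(r)$ steps $-\lambda_j$. Each of our linear forms
takes each value at most twice along this path. The corresponding product of
the $T_{\pm\lambda_j}$ therefore acts on $N'$ as $q\tau_\lambda$, where $q$
divides
\[
Q_r=\prod_\varphi\ \prod_{m\in\Z,\ |m|\le Cr}(\varphi+m)^2 .
\]
Here $C$ is a constant, and $\varphi$ runs over the nonconstant linear
factors of the $q_{\pm\lambda_j}|_Y$, listed with repetitions. Since
$\deg Q_r=O(r)$, we get $Q_r\cD_rv\subseteq\cF_{O(r)}v$.

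The elements $\nu\in\mu+\Lambda_c^+$ with $|\nu-\mu|\le r$ represent at
least $\varepsilon r^{d_S-d}$ classes modulo $L$, for some $\varepsilon>0$.
For each of them Lemma~\ref{lem-chamber} gives an element of $\cF_r$ mapping
$\Delta_{Y-\mu}$ injectively into $\Delta_{Y-\nu}$. Hence
$\dim\cF_{O(r)}v\geq\varepsilon r^{d_S-d}\dim\cD_rv$.
\end{proof}

The next statement concerns only Gelfand-Tsetlin modules. We include a
proof for completeness; the idea of intersecting the support with its
translates is found in \cite{W2}.

\begin{proposition}\label{prop-quot}
Let $J=\Ann S(a)$. Then $\GK(\cF/J)=2d_S$.
\end{proposition}

\begin{proof}
We may assume that $Y=\{a\}$. Let $c$ be a chamber with $S_c\neq0$ and
$\Lambda_c$ of rank $d_S$. Let $\mu\in c$, and let $\Phi_0$ be the Zariski
closure of $a-c$, an affine space of dimension $d_S$. For
$\beta\in\Lambda_c^+$, Lemma~\ref{lem-chamber} gives
$f_\beta\tau_{-\beta}\in\cF_{|\beta|}$ with $f_\beta\in R$ and
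$f_\beta(a-\mu-\beta)\neq0$.

Let $f\in R$ and $\nu\in c$. The element $ff_\beta\tau_{-\beta}$ maps
$S_\nu$ bijectively onto $S_{\nu+\beta}$ unless $ff_\beta$ vanishes at
$a-\nu-\beta$. So it lies in $J$ only if $f$ vanishes on $\Phi_0$. Elements
with different $\beta$ have different eigenvalues for the commutators with
the $x_i$, and these commutators preserve $J$. Counting the pairs
$(f|_{\Phi_0},\beta)$ gives $\GK(\cF/J)\geq2d_S$.

For the other inequality, cover the weights of $S(a)$ by finitely many
affine subspaces $\Phi$ of dimension at most $d_S$. Choose $b$ such that the
graded algebra $A$ vanishes in degrees $\geq b$, with $b\geq 1$. Let
$u\in\cF_r$. Suppose that, for all $g_1,\Phi,\Phi'$, the polynomial
$D_ru_{g_1}$ vanishes to order at least $b+\deg\fd$ along
$\Phi'\cap g_1\Phi$. We claim that $u\in J$.

Indeed, let $S_{g(0)}$ and $S_{g'(0)}$ be nonzero. The coefficient of $w$ in
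$u[g,g']$ is $g'(u_{g_1})$ with $g_1=g'^{-1}wg$, and $g_1$ sends the weight
$g^{-1}a$ to the weight $g'^{-1}a$. Since $D_r$ has order at most $\deg\fd$
at every point, this coefficient has order at least $b$ at $a$. By
Lemma~\ref{lem-denom}, a unit multiple of $u[g,g']$ lies in $\cA$ and has
components only in degrees $\geq b$. So it acts by zero, as claimed.

It remains to count these linear conditions on $u$. Fix $\Phi$, $\Phi'$ and
the linear part $w$ of $g_1$. Let $m$ be the dimension of the intersection
of the directions of $\Phi'$ and $w\Phi$. The set $\Phi'\cap g_1\Phi$ is
nonempty for $O(r^{\dim\Phi+\dim\Phi'-m})$ elements $g_1$ with $|g_1|\le r$.
By Lemma~\ref{lem-poles} each of them imposes $O(r^m)$ conditions. The total
is $O(r^{2d_S})$.
\end{proof}

\subsection{Proof of Theorem B}
The annihilator and the two dimensions are given by
Propositions~\ref{prop-ann}, \ref{prop-gk} and \ref{prop-quot}. They show
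that $M$ is holonomic if and only if $\gamma(N)=d$.

By Bernstein's inequality, every nonzero $\cD$-module has Gelfand-Kirillov
dimension at least $d$. A finitely generated one is called holonomic when
equality holds. Loeser and Sabbah \cite[\S1.2]{LS} proved two facts about
such modules. A holonomic $\cD$-module becomes finite-dimensional after
tensoring with $E$ over $\C[Y]$. Conversely, every $E*L$-module of finite
rank is spanned over $E$ by a holonomic $\cD$-submodule. Since $N$ is
simple, it is spanned by the finitely many $H_S$-translates of any nonzero
$\cD$-submodule. Hence $\gamma(N)=d$ if and only if $N$ has finite rank.
This is the equivalence of (1) and (2).

Finally, let $\mathbf p\in\Ass_\Gamma(eM)$. By
Proposition~\ref{prop-morita}, the module $(eM)_{\mathbf p}^{\oplus|W|}$ is
the sum of the $M_Z$ over the finitely many $Z$ with
$\fp_Z\cap\Gamma=\mathbf p$. Each nonzero $M_Z$ is identified with some
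$X_\mu$, a finite direct sum of twists of $N$ on which $\cO^\circ$ acts
through $E$. It has finite length exactly when $N$ has finite rank. So (2)
is equivalent to (3). \qed

\medskip
Corollary~\ref{corC} follows at once from Theorems~\ref{thmA} and
\ref{thmB}.

\section{Consequences and remaining questions}\label{sec-app}

At the two ends of the stratification the results take a simpler form.

\begin{corollary}\label{cor-one}
The simple $U$-modules of coheight at most one are holonomic. They are in
bijection with all the data having $\dim Y\le1$.
\end{corollary}

\begin{proof}
By Clifford theory, $N$ is a finite direct sum of simple $E*L$-modules. The
ring $E*L$ is $\C$ or a skew Laurent polynomial ring in one variable over
$E$. Its simple modules have finite rank.
\end{proof}

\begin{corollary}\label{cor-top}
The simple $U$-modules that are torsionfree of finite rank $r$ over $\Gamma$
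are in bijection with the simple $F*G$-modules $N$ of rank $r$, by
$N\mapsto\Soc_U(N^W)$. This parameter set depends neither on the arrows of
$Q$ nor on the $p_k$. For $r=1$ it is $H^1(G,F^\times)$.
\end{corollary}

\begin{proof}
For $Y=V$ all classes are moving singletons. So $A=\C$, $H=G$, and the
standard $\cF$-module is $N$ itself.
\end{proof}

For instance, let $\Psi$ be a $W$-invariant product of exponentials of
linear forms and of integer powers of gamma functions of arguments
$\ell(x)+\alpha$, with $\ell$ integral. Then $F^W\Psi$ contains a unique
simple $U$-submodule, and it has rank one. For $\ssl_2$ the simple modules
of rank one are described explicitly in \cite{GKM}.

Simple modules that are not holonomic do exist in our class. Stafford
\cite{St} constructed them for $\ssl_2\times\ssl_2$, whose central quotients
correspond to two vertices without arrows. The following questions are left
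open.

\begin{problems}
Fix a flat $Y$ of dimension at least two, and fix $S$.
\begin{enumerate}
\item Which $N$ of infinite rank satisfying \eqref{schur} give a standard
module with nonzero socle?
\item Which values does $\gamma(N)$ take on these $N$?
\end{enumerate}
\end{problems}

\subsection{Finite $W$-algebras of type $A$}
Consider the finite $W$-algebra of a nilpotent matrix with Jordan blocks
$l_1\le\dots\le l_m$. Let $Q$ be the quiver $1\to2\to\dots\to m-1$, with
$|I_k|=l_1+\dots+l_k$. Put $p_k=1$ for $k<m-1$, and let $p_{m-1}$ be monic
of degree $l_1+\dots+l_m$. Such polynomials parametrize the central
characters. The Gelfand-Tsetlin formulas of \cite{FMO} identify the
corresponding central quotient with $U$, and the image of the
Gelfand-Tsetlin subalgebra with $\Gamma$; see also \cite{Ha,WWY,We}. (The
formulas give a surjection. It is injective because the central quotient is
a domain of Gelfand-Kirillov dimension $2|I|$, whereas $\GK U\geq2|I|$ by
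Proposition~\ref{prop-quot} with $Y=V$.)

Theorems~\ref{thmA} and \ref{thmB} thus apply to all simple modules over
these $W$-algebras, with no regularity or integrality condition on the
central character. For an arbitrary Dynkin quiver, $U$ is, after a shift of
variables, a truncated shifted Yangian with numerical parameters \cite{We}.
So the results cover these algebras in types $D$ and $E$ as well.

\subsection{Modules over $\gl_n$}
Here $m=n$ and $|I_k|=k$. Simple Harish-Chandra modules are holonomic
\cite{Vo}. So, more generally, are all simple modules with isotropic
associated variety \cite[Theorem 1.2]{Lo}. By Corollary~\ref{corC}, each of
them is the socle of a standard module of finite rank. Thus each has a
Gelfand-Tsetlin realization \eqref{action} by difference operators on
vector-valued rational functions.

The diagonal Cartan subalgebra acts through affine combinations of the sums
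$\sum_{i\in I_k}x_i$. A simple module is therefore a weight module exactly
when these sums are constant on $Y$. For $n=3$ write $I_1=\{0\}$ and
$I_2=\{1,2\}$. Such a flat is a point or a line
$\{x_0=\beta,\ x_1+x_2=\alpha\}$. For a line, $A$ has one simple module and
$H$ is infinite dihedral. So Corollary~\ref{cor-one} recovers the
parametrization in \cite{GHN} by difference systems with a reflection.

We close with an example showing why the standard modules must be formed
after localization. For $\mathbf p\subset\Gamma$, let $M(\mathbf p)$ consist
of the elements of $M$ killed by a power of $\mathbf p$. It is asked in
\cite[Question 3.3]{FOS} whether a simple module is always the direct sum of
the $M(\mathbf p)$ over its associated primes.

\begin{example}
For every central character of $\gl_3$ there is a simple module $M$ of
coheight one with $M\neq\bigoplus_{\mathbf p\in\Ass M}M(\mathbf p)$.
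\end{example}

\begin{proof}
Choose $\alpha,\beta$ such that $\alpha-\beta\notin\Z$ and $p_2$ has no root
in $\alpha+\Z$. Let $Y=\{x_0=\beta,\ x_2=\alpha\}$, with coordinate $s=x_1$.
Then $A$ has one simple module and $H=L\cong\Z$. For $N=E$ the standard
$U$-module is $\bigoplus_{\mu\in\Lambda/L}\C(Y+\mu)$, with the natural
action of $U\subset F*\Lambda$. Let $M$ be its socle. The $M(\mathbf p)$ are
the intersections of $M$ with the summands.

Suppose that $M$ is their direct sum. Then the nonzero space $M\cap\C(Y)$ is
stable under the terms of $u_2^+$ and $u_2^-$ with $i=1$. The product of
these terms is multiplication by
\[
\frac{p_2(s)(s+1-\beta)}{(s-\alpha)(s+1-\alpha)} .
\]
Hence $M$ contains functions with poles of arbitrarily high order at
$s=\alpha$. But $M$ is cyclic, and by Lemma~\ref{lem-poles} the coefficients
of the elements of $U$ have only simple poles on the lines $Y+\mu$. So the
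pole orders in $M$ are bounded, a contradiction.
\end{proof}

\end{document}
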